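\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\mm}{\mathbb M}
\newcommand{\ev}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\A}{\mathcal A}

\title{Mean-field behavior far from the walls of strongly coupled Coulomb gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study classical point charges confined by oppositely charged hard walls in dimension $d\ge3$. The temperature and the surface charge are fixed and arbitrary, so the gas may be strongly correlated near the walls. We prove that it decouples away from them: the particles become locally independent, and their density is asymptotic to the solution of the Poisson--Boltzmann equation which blows up at the boundary. For two parallel plates this establishes the Gouy--Chapman tail of the density and Langmuir's law for the pressure at every coupling. In particular, like-charged plates always repel at large distances.
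\end{abstract}

\maketitle

\section{Introduction}

This article concerns the range of validity of mean-field theory for the electric double layer, the cloud of mobile counterions which neutralizes a charged surface. More than a century ago Gouy \cite{Gouy} and Chapman \cite{Chapman} described this cloud by the Poisson--Boltzmann equation. In the absence of added salt the equation makes two universal predictions. The density at a large distance $z$ from a plate is $1/(2\pi\ell_Bz^2)$, where $\ell_B$ is the Bjerrum length. The pressure between two plates at a large distance $D$ is $\pi k_BT/(2\ell_BD^2)$, a formula due to Langmuir \cite{Langmuir}. Neither expression involves the surface charge $\sigma$.

\medskip

The equation neglects correlations, which is justified when the coupling parameter $2\pi\ell_B^2\sigma$ is small. At large coupling it is qualitatively wrong. Simulations \cite{GJWL} and strong-coupling expansions \cite{Netz}, \cite{ST-PRL} show that the counterions collapse into a thin correlated layer, and that two plates of the same sign then \emph{attract} at short distances. It has nevertheless been argued that the two universal laws survive far enough from the walls, whatever the coupling; see \cite{Shk}, \cite{BAO}, \cite{CW}. These arguments are heuristic, and the analogous claim in two dimensions is false \cite{Jan}, \cite{ST}.

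To our knowledge, neither law has been proved at any fixed value of the coupling. Rigorous mean-field theorems such as those of \cite{Kennedy} and \cite{Lambert} send the coupling to zero. The estimates of \cite{AS}, \cite{T1}, \cite{T2} hold at fixed temperature, but they do not detect the small density in a region free of fixed charge. We prove both laws at every coupling, and we prove the first one for containers of arbitrary shape.

\medskip

Fix $d\ge3$ and $\beta>0$, and let $g(x)=|x|^{2-d}/((d-2)|\mathbb S^{d-1}|)$, so that $-\Delta g=\delta_0$. For $d=3$ these units correspond to $\beta=4\pi\ell_B$. A \emph{container} consists of a domain $\Omega$ in an ambient space $\mm$, a Coulomb kernel $G$, and a surface charge $b$ on $\partial\Omega$. We consider two families.

\smallskip

\noindent\emph{Plates.} Fix $\sigma_0,\sigma_1>0$. For $L\ge D$ let $\mm=(\rr/L\mathbb Z)^{d-1}\times\rr$, with last coordinate $z$, and let $\Omega=\{0<z<D\}$. The measure $b$ has density $\sigma_0$ on $\{z=0\}$ and $\sigma_1$ on $\{z=D\}$. The kernel solves $-\Delta G=\delta_0$ on $\mm$, with $G+|z|/(2L^{d-1})\to0$ as $|z|\to\infty$.

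\smallskip

\noindent\emph{Cavities.} Fix a smooth bounded domain $\Omega_1\subset\rr^d$ and a continuous function $\sigma>0$ on $\partial\Omega_1$. For $R\ge1$ let $\mm=\rr^d$, $\Omega=R\Omega_1$ and $G=g$, and let $b$ have surface density $\sigma(\cdot/R)$.

\smallskip

In both cases we assume that the total mass $n$ of $b$ is an integer. The counterions $X=\{x_1,\dots,x_n\}$ have the probability density $Z^{-1}e^{-\beta H}$ on $\Omega^n$, where
\begin{equation}\label{eq_H}
H=\sum_{i<j}G(x_i-x_j)-\sum_{i}(G*b)(x_i)+\frac12\iint G(x-y)\,b(\dd x)\,b(\dd y).
\end{equation}
We write $\rho$ for their mean density and $t(x)$ for the distance from $x$ to $\mm\setminus\Omega$. The mean-field prediction is $\rho_*=e^U$, where $U$ solves the Poisson--Boltzmann equation with infinite boundary values:
\begin{equation}\label{eq_PB}
\Delta U=\beta e^U\quad\text{in }\Omega,\qquad U(x)\to+\infty\quad\text{as }t(x)\to0 .
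\end{equation}
For plates we mean the explicit solution
\begin{equation}\label{eq_plates}
\rho_*(z)=\frac{2\pi^2}{\beta D^2\sin^2(\pi z/D)} .
\end{equation}
Our first result says that this prediction is asymptotically exact.

\begin{theorem}[Section \ref{Section_convergence}]\label{Theorem_density}
Fix $d\ge3$, $\beta>0$ and one of the above families of containers. For every $\delta>0$ there is a $T<\infty$ such that, in every container of the family,
\[
\Big|\frac{\rho(x)}{\rho_*(x)}-1\Big|\le\delta\qquad\text{whenever }t(x)\ge T.
\]
\end{theorem}

Two special cases are worth recording. Sending the second plate to infinity gives the Gouy--Chapman tail.

\begin{corollary}
For plates, and for all $\beta,\sigma_0,\sigma_1>0$,
\[
\lim_{z\to\infty}\ \limsup_{D\to\infty}\ \sup_{L\ge D}\ \Big|z^2\rho(z)-\frac2\beta\Big|=0 .
\]
\end{corollary}

\begin{corollary}\label{Corollary_cavity}
For cavities, $R^2\rho(Rx)\to e^{U_1(x)}$ as $R\to\infty$, locally uniformly in $\Omega_1$, where $U_1$ solves \eqref{eq_PB} in $\Omega_1$. The limit does not depend on $\sigma$.
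\end{corollary}

\begin{rmk}
If $\partial\Omega_1$ is connected and $\sigma$ is a multiple of its equilibrium density, then the wall charge exerts no force, and the model describes $n$ equal charges in a box. For this case Keller \cite{Keller} found, in a continuum theory, that the interior density saturates as the amount of gas grows. Corollary \ref{Corollary_cavity} derives the saturated profile from the particle system.
\end{rmk}

Next, we describe the local statistics.

\begin{theorem}[Section \ref{Section_convergence}]\label{Theorem_Poisson}
Along any sequence of containers of a fixed family and points $x$ with $t(x)\to\infty$, the point process $\{\rho_*(x)^{1/d}(x_i-x)\}_{i}$ converges in distribution to the Poisson process of unit intensity on $\rr^d$.
\end{theorem}

Our last result is Langmuir's law. The pressure between the plates is
\[
P(L,D)=\frac{1}{\beta L^{d-1}}\,\frac{\partial}{\partial D}\log Z,
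\]
and positive values correspond to repulsion.

\begin{theorem}[Section \ref{Section_pressure}]\label{Theorem_pressure}
For all $d\ge3$ and $\beta,\sigma_0,\sigma_1>0$,
\[
\lim_{D\to\infty}\ \sup_{L\ge D}\ \Big|D^2P(L,D)-\frac{2\pi^2}{\beta^2}\Big|=0 .
\]
In particular, the plates repel for all sufficiently large $D$.
\end{theorem}

\begin{rmk}
The estimates are uniform in $L$, so they apply to any thermodynamic limit $L\to\infty$. The distance beyond which they take effect depends on the coupling, and we do not estimate it.
\end{rmk}

\begin{rmk}
The restriction $d\ge3$ is essential. A ball of radius $t/2$ at distance $t$ from the walls holds about $t^{d-2}$ particles, and for $d=2$ there is nothing to average. At the exactly solvable temperature the planar tail is one half of the mean-field value \cite{Jan}. In the corresponding planar gases the particles in the uncharged region form a Bergman determinantal process \cite{BGNW}.
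\end{rmk}

Our approach comes from the work of Gorin and Shkolnikov \cite[Section 3]{GS} on the edge of multilevel Dyson Brownian motions. They study the conditional density of an edge particle given the others. It involves a singular sum over the whole system, and they show that this sum becomes deterministic by pairing a one-sided bound with an exact identity obtained through integration by parts. An explicit local law then remains. We follow the same plan for a counterion far from the walls.

In \cite{GS} the limiting value is supplied by the semicircle law. Here it is not known in advance, and it could depend on the correlated layer at the wall, about which very little can be said. We use superharmonicity for the one-sided bounds. For the exact identity we use a canonical form of the insertion formula of Widom and Georgii--Nguyen--Zessin \cite{Widom}, \cite{NZ}. Together they show that the logarithm of the conditional density nearly solves \eqref{eq_PB} at every large scale. The equation then erases the influence of the wall layer.

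\medskip

The article is arranged as follows. Section \ref{Section_prelim} fixes the notation. Section \ref{Section_conditional} contains upper and lower bounds on the conditional density. In Section \ref{Section_limit} we identify its limit and prove Theorems \ref{Theorem_density} and \ref{Theorem_Poisson}. Section \ref{Section_pressure} treats the pressure.

\section{Preliminaries}\label{Section_prelim}

The constants $C,c>0$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $d$, $\beta$ and the family of containers. We write $\|\cdot\|_p$ for the norm in $L^p$ of the probability space, $|x-y|$ for the distance in $\mm$, and $m(f)$ for the integral of $f$ against a measure or density $m$.

Put $\Lambda=L$ for plates and $\Lambda=R$ for cavities. Then
\[
n\asymp\Lambda^{d-1},\qquad t(x)\lesssim\Lambda\lesssim n^{1/2}.
\]
All our results concern large $t$, so we assume that $\Lambda$ and $D$ are large.

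For plates, $G$ is $L^{2-d}$ times a fixed function of $x/L$. Hence, in both families and for $x,y$ within distance $\Lambda$ of $\Omega$,
\begin{equation}\label{eq_G}
|G(x-y)-g(x-y)|\lesssim\Lambda^{2-d},\qquad |\nabla G(x-y)|\lesssim|x-y|^{1-d}.
\end{equation}
In particular, $-C\Lambda^{2-d}\le G(x-y)\le C|x-y|^{2-d}$. We also have
\begin{equation}\label{eq_b}
b(B(x,r))\lesssim r^{d-1}\quad\text{for all }x,r,\qquad b(B(x,r))\gtrsim r^{d-1}\quad\text{for }x\in\partial\Omega,\ r\le\Lambda .
\end{equation}

In a smooth bounded domain, \eqref{eq_PB} has a unique solution, and $U+2\log t$ is bounded; see \cite{LM}. The solution in $R\Omega_1$ is $U_1(\cdot/R)-2\log R$. Using this, or \eqref{eq_plates}, together with the interior gradient estimate for the Poisson equation, we get
\begin{equation}\label{eq_U}
\rho_*\asymp t^{-2},\qquad|\nabla U|\lesssim t^{-1}.
\end{equation}

Fix a smooth radial probability density $\eta$ supported in the unit ball, and put $\eta_s=s^{-d}\eta(\cdot/s)$. By Newton's theorem, for $s<\Lambda/4$ the function $G-G*\eta_s=g-g*\eta_s$ is nonnegative and supported in $B(0,s)$. Moreover, $|G*\eta_s|\lesssim s^{2-d}$ in the range of \eqref{eq_G}.

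\medskip

For a finite set $W\subset\Omega$ let $\mu_W$ be its counting measure, and define on all of $\mm$
\[
\varphi_W=G*(\mu_W-b),\qquad A_W=\int_\Omega e^{-\beta\varphi_W},\qquad a_W=\frac{n\,e^{-\beta\varphi_W}}{A_W},\qquad u_W=\log a_W .
\]
The conditional density of $x_i$ given the other particles is $a_{X\setminus x_i}/n$. In order to control high moments we hide several particles at once. Set
\[
q=16d,\qquad Y=\{x_{q+1},\dots,x_n\},\qquad a=a_Y,\qquad u=u_Y .
\]
Then $\Delta u=\beta\mu_Y$ in $\Omega$. Given $Y$, the conditional density of $(x_1,\dots,x_q)$ is
\begin{equation}\label{eq_cond}
\frac1\Gamma\,\prod_{i=1}^q\frac{a(y_i)}{n}\,\prod_{i<j\le q}e^{-\beta G(y_i-y_j)},
\end{equation}
where $\Gamma$ is the normalizing constant. We write $\widetilde a$ for $n$ times the conditional density of $x_1$ given $Y$, so that $\ev\,\widetilde a=\rho$.

Finally, the correlation functions are
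\[
\rho_j(y_1,\dots,y_j)=\frac{n!}{(n-j)!\,Z}\int_{\Omega^{n-j}}e^{-\beta H(y_1,\dots,y_j,\,\cdot\,)} .
\]
We use this formula for all $y_i\in\mm$, including points outside of $\Omega$.

\section{Analysis of the conditional density}\label{Section_conditional}

We need three estimates. The first is a particle version of the interior bound of Keller and Osserman \cite{Keller}, \cite{Osserman}. Its proof adapts the mean value arguments of Thoma \cite{T1}, \cite{T2} to a scale proportional to $t$.

\begin{lemma}\label{Lemma_correlations}
For all $j\le n$ and $y_1,\dots,y_j\in\mm$,
\[
\rho_j(y_1,\dots,y_j)\le C^j\prod_{i=1}^j(1+t(y_i))^{-2}.
\]
\end{lemma}

The second says that the normalization of the conditional density is insensitive to a few particles.

\begin{lemma}\label{Lemma_upper}
\emph{(a)} For $x\in\Omega$ we have $\|a(x)\|_q\lesssim(1+t(x))^{-2}$.

\emph{(b)} There is a $Y$-measurable random variable $\eps\ge n^{-1/4}$ with $\|\eps\|_q\lesssim n^{-1/4}$ such that
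\[
\Big|\log\frac{\widetilde a(y)}{a(y)}\Big|\le C\eps,\qquad\Big|\log\frac{A_{Y\cup W}}{A_Y}\Big|\le C\eps
\]
for all $y\in\Omega\setminus Y$ and all $W\subset\Omega$ with at most $q$ points.

\emph{(c)} If $t=t(x)\ge1$ and $f\lesssim1$ is a probability density supported in $B(x,t/2)$, then $\|\widetilde a(f)-a(f)\|_2\lesssim t^{-9/4}$.
\end{lemma}

The third contains the only lower bound that we extract from the wall layer.

\begin{lemma}\label{Lemma_lower}
If $t=t(x)$ is large and $1\le s\le t/2$, then
\[
\|u*\eta_s(x)\|_q\lesssim\log t,\qquad\ev|\nabla u(x)|\lesssim\frac{\log t}{t}.
\]
\end{lemma}

We prove the three lemmas in turn.

\begin{proof}[Proof of Lemma \ref{Lemma_correlations}]
Fix distinct points $y_1,\dots,y_{j-1}$ and put
\[
w(x)=\frac{\rho_j(y_1,\dots,y_{j-1},x)}{\rho_{j-1}(y_1,\dots,y_{j-1})},\qquad M=\sup_{\overline\Omega}\,(1+t)^2w .
\]
We can write $w(x)=\lambda\,\ev'[e^{-\beta\varphi(x)}]$ with a constant $\lambda>0$. Here $\ev'$ refers to $n-j$ mobile particles in $\Omega$, in the field of the walls and of charges frozen at $y_1,\dots,y_{j-1}$. The potential is $\varphi=G*(\mu-b)$, where $\mu$ counts all these $n-1$ particles. Inside $\Omega$, the function $w$ is the mean density of the mobile particles when there are $n-j+1$ of them.

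The function $w$ is bounded, continuous, and subharmonic off $\partial\Omega$. The measure $\mu-b$ has total mass $-1$. Hence, at infinity, $w$ tends to $0$ for plates and tends to $\lambda$ from above for cavities. In both cases the maximum principle gives $w\le M$ on all of $\mm$. It remains to show that $M\lesssim1$.

Green's formula in the ball $B(x,4r)$, \eqref{eq_b} and Jensen's inequality give
\begin{equation}\label{eq_mean_value}
e^{-\beta\varphi(x)}\le\exp\Big(-cr^{2-d}\mu(B(x,2r))+Cr\Big)\avg_{\partial B(x,4r)}e^{-\beta\varphi}.
\end{equation}
The term $Cr$ can be omitted if the ball does not meet $\partial\Omega$.

Fix a small $r_0>0$. Given $x_0\in\overline\Omega$, put $r=\max(r_0,t(x_0)/10)$ and $B=B(x_0,r)$. Dropping the negative term in \eqref{eq_mean_value} and averaging over the radii yields
\[
w(x_0)\le e^{Cr_0}\avg_Bw .
\]
For $Q\ge1$ let
\[
w_Q(x)=\lambda\,\ev'\big[e^{-\beta\varphi(x)};\ \mu(B(x,2r))\ge Qr^{d-2}\big].
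\]
By \eqref{eq_mean_value}, on $B$ we have
\[
w_Q\lesssim e^{-cQ}\sup_{B(x_0,5r)}w\lesssim e^{-cQ}M(1+t(x_0))^{-2}.
\]
The integral of $w-w_Q$ over $B\cap\Omega$ is the expected number of mobile particles in $B$ with fewer than $Qr^{d-2}$ other particles within distance $2r$. Since $B$ has diameter $2r$, this number is at most $Qr^{d-2}+1$.

The set $B\setminus\Omega$ is empty unless $t(x_0)\le r_0$. In that case it occupies at most $60\%$ of $B$, and $w\le M$ on it. Choose $r_0$ so that $0.6\,e^{Cr_0}(1+r_0)^2\le0.7$. Collecting the three contributions, we obtain
\[
(1+t(x_0))^2w(x_0)\le CQ+\big(0.7+Ce^{-cQ}\big)M .
\]
We now take $Q$ large and then the supremum over $x_0$.
\end{proof}

We will use two consequences of Lemma \ref{Lemma_correlations}, both obtained by expanding in factorial moments. For every fixed $\theta>0$ and every $f\ge0$,
\begin{equation}\label{eq_counts}
\ev\sum_if(x_i)\,e^{\theta\mu_X(B(x_i,6))}\le C_\theta\int_\Omega f .
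\end{equation}
If $t=t(x)$ is large and $s\asymp t^{3/4}$, then $s^dt^{-2}\gtrsim1$, and so
\begin{equation}\label{eq_mu_moments}
\|\mu_X*\eta_s(x)\|_2\lesssim t^{-2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{Lemma_upper}]
(a) The lower bound on $G$ gives $\Gamma\le2$. The function $\rho_q$ is $n!/(n-q)!$ times the expectation of \eqref{eq_cond}, and this formula holds on all of $\mm^q$. Therefore
\begin{equation}\label{eq_product}
\ev\prod_{i=1}^qa(y_i)\lesssim\rho_q(y_1,\dots,y_q)\prod_{i<j}e^{\beta G(y_i-y_j)}.
\end{equation}
Consider the spheres $S_1,\dots,S_q$ around $x$ with radii $i\max(1,t(x))/(2q)$. As in \eqref{eq_mean_value}, we have $a(x)\lesssim\avg_{S_i}a$ for each $i$. Multiply these $q$ inequalities and apply \eqref{eq_product} and Lemma \ref{Lemma_correlations}. The exponential factors are bounded because the spheres are at distance at least $1/(2q)$ from each other.

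\smallskip

(b) Define
\[
\eps=n^{-1/4}+\sup_{y\in\Omega}\ \frac1n\int_\Omega a(x)\,|G(x-y)|\,\dd x .
\]
Split the integral at $|x-y|=r:=n^{1/4}$. Since $\int_\Omega a=n$ and $q>d/2$, H\"older's inequality gives
\[
\eps\lesssim n^{-1/4}+r^{2-d}+\frac{r^2}{n}\Big(\int_\Omega a^q\Big)^{1/q}.
\]
By (a), $\ev\int_\Omega a^q\lesssim n$. Hence $\|\eps\|_q\lesssim n^{-1/4}$.

Each of the quantities $A_{Y\cup W}/A_Y$, $\Gamma$ and $\Gamma\,\widetilde a(y)/a(y)$ is an average of $e^{-\beta\Sigma}$. Here $\Sigma$ is a sum of boundedly many values of $G$, and each of them involves a variable that is integrated against the probability density $a/n$. Such an average is at most $e^{C\Lambda^{2-d}}\le e^{C\eps}$. By Jensen's inequality it is at least $e^{-C\eps}$. This proves (b).

\smallskip

(c) On the event $\{\eps\le n^{-1/8}\}$ we have $|\widetilde a(f)-a(f)|\lesssim n^{-1/8}a(f)$. The complement has probability $O(n^{-q/8})$, and $\widetilde a(f)+a(f)\lesssim n$ always. Thus the norm is $O(n^{-1/8}t^{-2}+n^{1-q/16})$. This is $O(t^{-9/4})$ because $t\lesssim n^{1/2}$ and $q\ge48$.
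\end{proof}

\begin{proof}[Proof of Lemma \ref{Lemma_lower}]
The main step is the bound
\begin{equation}\label{eq_lower_tail}
\ev\exp\big(-\tfrac12\,u_X*\eta(x)\big)\lesssim t^{C}.
\end{equation}
We will compare the potential at $x$ with the potential felt by some particle. A part of the wall charge serves to build a barrier which penalizes the distant particles.

Let $x_0\in\partial\Omega$ be a point nearest to $x$. For a large constant $K$ put
\[
b'(\dd y)=\min\Big(1,\frac{K}{|y-x_0|}\Big)\,b(\dd y),\qquad h=G*b' .
\]
Let $x'$ be within distance $1$ of $\Omega$, and put $\ell=|x'-x_0|$. By \eqref{eq_G} and \eqref{eq_b},
\[
\int_{B(x_0,2\ell)}|G(x'-y)|\,b'(\dd y)+\int_{B(x_0,2\ell)^c}|G(x_0-y)-G(x'-y)|\,b'(\dd y)\lesssim K .
\]
Thus $h(x_0)-h(x')=\int_{B(x_0,2\ell)}G(x_0-y)\,b'(\dd y)+O(K)$. The total mass of $b'$ is $O(K\Lambda^{d-2})$, so replacing $G$ by $g$ in this integral costs another $O(K)$. Applying \eqref{eq_b} once more, we find
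\begin{equation}\label{eq_barrier}
cK\log(2+\ell)-C_K\le h(x_0)-h(x')\le C_K\log(2+\ell).
\end{equation}

Consider $\Psi=(\varphi_X+h)*\eta$. The measure $\mu_X-b+b'$ has positive total mass. Hence, at infinity, $\Psi$ tends to $-\infty$ for plates and tends to $0$ from above for cavities. In both cases it attains its maximum. Since
\[
\Delta\Psi=(b-b'-\mu_X)*\eta\ge-\mu_X*\eta,
\]
the maximum is attained at a point $y$ within distance $1$ of some particle $x_i$.

The function $\Psi(y)-\Psi$ is nonnegative and vanishes at $y$. On $B(y,4)$ its Laplacian is $O(1+N_i)$, where $N_i=\mu_X(B(x_i,6))$. Subtract the Newtonian potential of this Laplacian and apply Harnack's inequality to get
\[
\Psi(x)\le\Psi(y)\le\Psi(x_i)+C(1+N_i).
\]
Newton's theorem and \eqref{eq_b} give $\varphi_X*\eta(x_i)\le\varphi_{X\setminus x_i}(x_i)+C$. The lower bound on $G$ gives $A_X\le2A_{X\setminus x_i}$. Combining these facts with \eqref{eq_barrier}, we arrive at
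\begin{equation}\label{eq_max}
-u_X*\eta(x)\le C_K\log t+\max_i\Big\{-u_{X\setminus x_i}(x_i)+CN_i-cK\log(2+|x_i-x_0|)\Big\}.
\end{equation}

The conditional density of $x_i$ is $a_{X\setminus x_i}/n$, so for $f\ge0$ we have the exact identity
\[
\ev\sum_if(x_i)\,e^{-u_{X\setminus x_i}(x_i)}=\int_\Omega f .
\]
Exponentiate one half of \eqref{eq_max}, bound the maximum by the sum, and use $e^{(v+v')/2}\le e^v+e^{v'}$. The last identity and \eqref{eq_counts} bound the left-hand side of \eqref{eq_lower_tail} by
\[
Ct^{C_K}\int_\Omega(2+|y-x_0|)^{-cK/2}\,\dd y .
\]
Taking $cK>2d$ proves \eqref{eq_lower_tail}.

\smallskip

By Lemma \ref{Lemma_upper}(b) and the lower bound on $G$,
\[
u=u_X+\beta\sum_{j\le q}G(\cdot-x_j)+\log\frac{A_X}{A_Y}\ge u_X-C\eps\qquad\text{in }\Omega .
\]
Subharmonicity of $u$ and Jensen's inequality now give
\[
u_X*\eta(x)-C\eps\le u*\eta(x)\le u*\eta_s(x)\le\log\big(a*\eta_s(x)\big).
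\]
The first claim follows from \eqref{eq_lower_tail} and Lemma \ref{Lemma_upper}.

For the second claim we use the decomposition
\[
u=u*\eta_r-\beta(g-g*\eta_r)*\mu_Y .
\]
With $r=1$ it shows that $\ev|u|\lesssim\log t$ on $B(x,t/2)$. With $r=t/4$ and Lemma \ref{Lemma_correlations} it then gives
\[
\ev|\nabla u(x)|\lesssim\frac{\log t}{r}+t^{-2}\int_{|y|\le r}|y|^{1-d}\,\dd y\lesssim\frac{\log t}t.\qedhere
\]
\end{proof}

\section{Limit theorem for the conditional density}\label{Section_limit}

\subsection{Statement and heuristics}

We now show that the conditional density is asymptotically deterministic. Below, $\omega(t)$ denotes a decreasing function which tends to $0$ as $t\to\infty$. It depends only on $d$, $\beta$ and the family of containers, and it may change from line to line.

\begin{theorem}\label{Theorem_conditional}
Let $t=t(x_0)$ be large, and put $s=t^{3/4}$ and $V=u*\eta_s-U$. Then
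\begin{equation}\label{eq_main}
\ev\Big|\frac{a(x_0)}{\rho_*(x_0)}-1\Big|\le\omega(t),\qquad t^{2-d}\int_{B(x_0,t/3)}\ev|\nabla V|^2\le\omega(t).
\end{equation}
\end{theorem}

Here is the informal reason. A ball of radius $s$ holds many particles, so $\mu_Y$ should be close to its conditional intensity $e^u$. The equation $\Delta u=\beta\mu_Y$ then becomes $\Delta V\approx\beta\rho_*(e^V-1)$. For an exact solution, $V^2$ and $V^4$ are subharmonic, so bounds at a fixed distance from the walls propagate to the whole container. Moreover, $\rho_*\asymp t^{-2}$, so the nonlinear term forces a definite decrease of $V^2$ over each dyadic range of $t$. The next three subsections carry out these steps in expectation, with errors that are summable over the dyadic ranges.

\subsection{Limiting equation}

Put $\kappa=1/20$. Let $T_0$ be a large constant.

\begin{proposition}\label{Proposition_equation}
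Let $t=t(x_0)\ge T_0$, $s=t^{3/4}$, $V=u*\eta_s-U$ and $p\in\{2,4\}$. On $B(x_0,t/2)$ we have
\begin{equation}\label{eq_equation}
\Delta\,\ev[V^p]=\mathcal D_p+O(t^{-2-\kappa}),
\end{equation}
where
\[
\mathcal D_p=p(p-1)\,\ev\big[V^{p-2}|\nabla V|^2\big]+\beta p\,\rho_*\,\ev\big[V^{p-1}(e^V-1)\big].
\]
Both terms of $\mathcal D_p$ are nonnegative.
\end{proposition}

\begin{proof}
Fix $x\in B(x_0,t/2)$, and put $f=\eta_s(x-\cdot)$ and $V=V(x)$. Lemma \ref{Lemma_lower} and \eqref{eq_U} give $\|V\|_q\lesssim\log t$. Since $\Delta V=\beta(\mu_Y(f)-\rho_*)$, it suffices to show that
\begin{equation}\label{eq_goal}
\ev\big[V^{p-1}\mu_Y(f)\big]=\ev\big[V^{p-1}e^{u*\eta_s(x)}\big]+O(t^{-2-\kappa}).
\end{equation}

Let $V^+$ be defined like $V$, with $Y\cup\{x_1\}$ in place of $Y$. It is a symmetric function of $x_1,x_{q+1},\dots,x_n$. Exchangeability therefore gives the exact identity
\begin{equation}\label{eq_exchange}
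\ev\big[(V^+)^{p-1}\mu_Y(f)\big]=(n-q)\,\ev\big[(V^+)^{p-1}f(x_1)\big].
\end{equation}
We have
\[
V-V^+=\beta\,G*\eta_s(x-x_1)+\log\frac{A_{Y\cup\{x_1\}}}{A_Y}.
\]
By Lemma \ref{Lemma_upper}(b) it follows that
\[
|(V^+)^{p-1}-V^{p-1}|\le\Xi:=C(s^{2-d}+\eps)(1+|V|+\eps)^2 .
\]
The variable $\Xi$ is $Y$-measurable, and $\|\Xi\|_2\lesssim t^{-1/2}\log^2t$. Replace $V^+$ by $V$ on both sides of \eqref{eq_exchange}, and condition on $Y$ on the right. This gives
\[
\ev\big[V^{p-1}\mu_Y(f)\big]=\Big(1-\frac qn\Big)\ev\big[V^{p-1}\widetilde a(f)\big]+O\Big(\ev\big[\Xi\,\big(\mu_Y(f)+\widetilde a(f)\big)\big]\Big).
\]
By \eqref{eq_mu_moments}, parts (a) and (c) of Lemma \ref{Lemma_upper}, and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq_step}
\ev\big[V^{p-1}\mu_Y(f)\big]=\ev\big[V^{p-1}a(f)\big]+O(t^{-9/4}\log^3t).
\end{equation}

Now let $|y-x|\le s$. Integrating the gradient bound of Lemma \ref{Lemma_lower} along segments, we get
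\begin{equation}\label{eq_oscillation}
\ev|u(y)-u*\eta_s(x)|\lesssim t^{-1/4}\log t .
\end{equation}
We use the inequality $|e^v-e^{v'}|\le(e^v+e^{v'})\min(1,|v-v'|)$, together with $e^{u*\eta_s(x)}\le a(f)$. H\"older's inequality and Lemma \ref{Lemma_upper}(a) yield
\begin{equation}\label{eq_a_smooth}
\big\|a(y)-e^{u*\eta_s(x)}\big\|_2\lesssim t^{-2}\big(\ev|u(y)-u*\eta_s(x)|\big)^{1/4}\lesssim t^{-2-1/16}\log t .
\end{equation}
Average this over $y$ with the weight $f$ and insert it into \eqref{eq_step} to obtain \eqref{eq_goal}.
\end{proof}

\subsection{Tightness}

For $t(x)\ge T_0/2$ define the continuous functions
\[
m_p(x)=\ev\big[\big(u*\eta_{t(x)^{3/4}}(x)-U(x)\big)^p\big],\qquad p\in\{2,4\}.
\]
Let $x_0$, $t$ and $V$ be as in Proposition \ref{Proposition_equation}. At a point $x\in B(x_0,t/2)$, the two smoothing scales $t^{3/4}$ and $t(x)^{3/4}$ are comparable. As in \eqref{eq_oscillation}, the two smoothed versions of $u$ differ by $O(t^{-1/4}\log t)$ in $L^1$. They differ by $O(\log t)$ in $L^4$, and hence by $O(t^{-1/12}\log t)$ in $L^2$. Therefore
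\begin{equation}\label{eq_scale}
m_p=\ev[V^p]+O(t^{-\kappa})\qquad\text{on }\overline{B(x_0,t/2)} .
\end{equation}

Write $\A F(x_0)$ for the average of a function $F$ over $\partial B(x_0,t/2)$. Let $\mathcal G$ be the Green function of this ball with pole $x_0$. It is radial, and $\int\mathcal G\asymp t^2$. Green's formula, \eqref{eq_equation} and \eqref{eq_scale} give
\begin{equation}\label{eq_submean}
\A m_p(x_0)-m_p(x_0)=\int\mathcal G\,\mathcal D_p+O(t^{-\kappa}).
\end{equation}

Our comparison functions are $\psi_\alpha=e^{\alpha U/2}\asymp t^{-\alpha}$, for $0<\alpha\le1$. By \eqref{eq_PB} and \eqref{eq_U},
\[
\Delta\psi_\alpha=\Big(\frac{\alpha\beta}2\rho_*+\frac{\alpha^2}4|\nabla U|^2\Big)\psi_\alpha\asymp\alpha\,t^{-2}\psi_\alpha .
\]
Consequently, uniformly in $\alpha$,
\begin{equation}\label{eq_psi}
\A\psi_\alpha-\psi_\alpha\asymp\alpha\,\psi_\alpha .
\end{equation}

\begin{proposition}\label{Proposition_tightness}
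We have $m_4\lesssim1$ on $\{t\ge T_0/2\}$.
\end{proposition}

\begin{proof}
Let $F=m_4+C_1\psi_\kappa$ with a large constant $C_1$. By \eqref{eq_submean}, \eqref{eq_psi} and $\mathcal D_4\ge0$, we have $\A F>F$ wherever $t\ge T_0$. The maximum of $F$ over the compact set $\{t\ge T_0/2\}$ is therefore attained at a point with $t<T_0$. There $F\lesssim1$ by Lemma \ref{Lemma_lower}.
\end{proof}

\subsection{Convergence to the limit}\label{Section_convergence}

\begin{proof}[Proof of Theorem \ref{Theorem_conditional}]
We first turn the nonlinear term in $\mathcal D_2$ into a lower bound in terms of $m_2$. On $B(x_0,t/2)$ we have $\ev[V^4]\lesssim1$, by Proposition \ref{Proposition_tightness} and \eqref{eq_scale}. H\"older's inequality gives
\[
\ev[V^2]\le\ev\big[V^2;|V|\le1\big]+\ev\big[|V|;|V|>1\big]^{2/3}\,\ev[V^4]^{1/3}.
\]
Since $v(e^v-1)\ge c\min(v^2,|v|)$, it follows that
\[
\ev[V(e^V-1)]\ge c\,\ev[V^2]^{3/2}.
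\]
By \eqref{eq_equation} we have $\Delta\ev[V^2]\ge-Ct^{-2-\kappa}$. Hence the average of $\ev[V^2]$ with the radial weight $\mathcal G$ is at least $m_2(x_0)-Ct^{-\kappa}$. Jensen's inequality, \eqref{eq_submean} and $m_2\lesssim1$ now yield
\begin{equation}\label{eq_decay}
\A m_2-m_2\ge c\,m_2^{3/2}-Ct^{-\kappa}\qquad\text{on }\{t\ge T_0\}.
\end{equation}

Fix $\delta>0$. Choose $\alpha$ small and $T\ge T_0$ large, both depending on $\delta$. Then choose $K$ so that $K\psi_\alpha\ge m_2$ on $\{T/2\le t\le T\}$. By Proposition \ref{Proposition_tightness} and \eqref{eq_U}, this $K$ can be taken independent of the container. We claim that
\begin{equation}\label{eq_comparison}
m_2\le\delta+K\psi_\alpha\qquad\text{on }\{t\ge T/2\}.
\end{equation}
If not, then $m_2-K\psi_\alpha$ has a maximum larger than $\delta$ at a point with $t>T$. At that point \eqref{eq_psi} gives
\[
\A m_2-m_2\le K(\A\psi_\alpha-\psi_\alpha)\le C\alpha K\psi_\alpha\le C\alpha\,m_2 .
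\]
Combining this with \eqref{eq_decay} and dividing by $m_2>\delta$, we get
\[
c\,\delta^{1/2}\le C\alpha+CT^{-\kappa}/\delta .
\]
This is false for small $\alpha$ and large $T$, which proves \eqref{eq_comparison}. As $\delta$ was arbitrary, $m_2\le\omega(t)$.

Lemma \ref{Lemma_upper}(a) and Jensen's inequality give $\|e^V\|_2\lesssim1$. Hence, at $x_0$,
\[
\ev|e^V-1|\le\|1+e^V\|_2\,\|V\|_2\le\omega(t).
\]
Since $e^{u*\eta_s}=\rho_*e^V$, the first bound in \eqref{eq_main} follows from \eqref{eq_a_smooth}. The second follows from \eqref{eq_submean} with $p=2$, because $\mathcal D_2\ge2\,\ev|\nabla V|^2$ and $\mathcal G\gtrsim t^{2-d}$ on $B(x_0,t/3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem_density}]
Let $t=t(x)$, $s=t^{3/4}$ and $f=\eta_s(x-\cdot)$. By \eqref{eq_U}, we have $\rho_*=(1+O(t^{-1/4}))\rho_*(x)$ on the support of $f$. We saw in the proof of Lemma \ref{Lemma_correlations} that $\rho$ is subharmonic in $\Omega$. Thus Lemma \ref{Lemma_upper}(c) and Theorem \ref{Theorem_conditional} give
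\[
\rho(x)\le\rho(f)=\ev\,\widetilde a(f)\le(1+\omega(t))\,\rho_*(x).
\]
In the other direction, parts (a) and (b) of Lemma \ref{Lemma_upper} give
\[
\rho(x)=\ev\,\widetilde a(x)\ge\ev\big[a(x)(1-C\eps)\big]\ge(1-\omega(t))\,\rho_*(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem_Poisson}]
Let $f_0\ge0$ be continuous, compactly supported and not identically zero. Put
\[
f(y)=f_0\big(\rho_*(x)^{1/d}(y-x)\big),\qquad\mathcal L(\theta)=\ev\,e^{-\theta\mu_X(f)},\quad0\le\theta\le1 .
\]
The support of $f$ has diameter $O(t^{2/d})=o(t)$. By Lemma \ref{Lemma_correlations}, $\mu_X(f)$ is bounded in $L^2$, and each of $x_1,\dots,x_q$ lies in the support with probability $O(1/n)$. We may therefore add or remove these particles at a cost $o(1)$. Exchangeability, used as in \eqref{eq_exchange}, gives
\[
-\mathcal L'(\theta)=\ev\big[\widetilde a(fe^{-\theta f})\,e^{-\theta\mu_Y(f)}\big]+o(1).
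\]
Since $\int fe^{-\theta f}\asymp t^2$, Lemma \ref{Lemma_upper}(c) and Theorem \ref{Theorem_conditional} show that $\widetilde a(fe^{-\theta f})\to\int f_0e^{-\theta f_0}$ in $L^1$. Hence, uniformly in $\theta$,
\[
-\mathcal L'(\theta)=\mathcal L(\theta)\int f_0e^{-\theta f_0}+o(1).
\]
It follows that $\mathcal L(1)\to\exp\big(-\int(1-e^{-f_0})\big)$, which is the Laplace functional of the Poisson process.
\end{proof}

\section{The pressure between two plates}\label{Section_pressure}

It remains to prove Theorem \ref{Theorem_pressure}. We express the pressure through the field in the middle of the slab, where Theorem \ref{Theorem_conditional} applies. All the estimates below are uniform in $L\ge D$. By translation invariance, expectations of local quantities depend only on $z$.

\begin{proof}[Proof of Theorem \ref{Theorem_pressure}]
Let $\theta(z)$ be a smooth function which equals $0$ for $z\le3D/8$ and $1$ for $z\ge5D/8$, and satisfies $0\le\theta'\lesssim1/D$. The map $z\mapsto z+\delta\theta(z)$ sends the slab of width $D$ onto the slab of width $D+\delta$. Make this change of variables in $Z$ and differentiate at $\delta=0$. With $\nu=\mu_X-b$ we get
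\begin{equation}\label{eq_pressure}
P=\frac1\beta\int\theta'\rho\,\dd z-\frac{\ev\,\mathcal W}{L^{d-1}},\qquad
\mathcal W=\frac12\iint_{x\ne x'}\big(\theta(z)-\theta(z')\big)\,\partial_zG(x-x')\,\nu(\dd x)\,\nu(\dd x').
\end{equation}

\smallskip

\emph{The field in the middle of the slab.} Put $s=(D/2)^{3/4}$, $\phi=\varphi_X*\eta_s$, $V=u*\eta_s-U$ and $I=\{|z-D/2|\le D/7\}$. On $I$ we have
\[
\beta\nabla\phi+\nabla U=-\nabla V+\beta\sum_{j\le q}\nabla G*\eta_s(\cdot-x_j).
\]
For $x\in I$ we distinguish whether or not $|x-x_j|\ge D/8$. Then \eqref{eq_G} and Lemma \ref{Lemma_correlations} give
\[
\ev|\nabla G*\eta_s(x-x_j)|^2\lesssim D^{2-2d}+n^{-1}D^{-2}s^{2-d}\lesssim D^{-4}.
\]
Apply Theorem \ref{Theorem_conditional} at a point of the midplane. The ball $B(x_0,D/6)$ has cross sections of radius at least $cD$ over $I$. We conclude that
\begin{equation}\label{eq_field}
\int_I\ev|\beta\nabla\phi+\nabla U|^2\,\dd z=o(D^{-1}),\qquad\int_I\ev|\nabla\phi|^2\,\dd z\lesssim D^{-1},
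\end{equation}
where the second bound also uses \eqref{eq_U}.

\smallskip

\emph{Reduction to the Maxwell stress.} The system is neutral, so $\nabla\phi$ decays exponentially as $|z|\to\infty$. Integration by parts gives
\begin{equation}\label{eq_Maxwell}
\mathcal M:=\int_\mm\theta\,\partial_z\phi\;(\nu*\eta_s)=-\int_\mm\theta\,\partial_z\phi\,\Delta\phi=\int_\mm\theta'\Big((\partial_z\phi)^2-\frac12|\nabla\phi|^2\Big).
\end{equation}
In the first integral, replace $\theta$ on each smeared charge by its value at the center of that charge. This gives $\mathcal M=\mathcal W_s+\mathcal R$, where
\[
\mathcal R=\int\nu(\dd x')\int\eta_s(x-x')\big(\theta(z)-\theta(z')\big)\,\partial_z\phi(x)\,\dd x .
\]
By antisymmetry, the main term $\mathcal W_s$ is given by the formula for $\mathcal W$ with $G*\eta_s*\eta_s$ in place of $G$.

By Newton's theorem, only pairs at distance at most $2s$ contribute to $\mathcal W_s-\mathcal W$. For such a pair, $\theta(z)-\theta(z')$ vanishes unless both points are particles in $I$. Lemma \ref{Lemma_correlations} therefore gives
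\[
\frac{\ev|\mathcal W_s-\mathcal W|}{L^{d-1}}\lesssim D\cdot D^{-4}\int_{|x|\le2s}\frac{|x|}{D}\,|x|^{1-d}\,\dd x\lesssim D^{-5/2}.
\]
Likewise, only particles in $I$ contribute to $\mathcal R$. By \eqref{eq_mu_moments} and \eqref{eq_field},
\[
\frac{\ev|\mathcal R|}{L^{d-1}}\lesssim\frac sD\int_I\|\mu_X*\eta_s\|_2\,\|\nabla\phi\|_2\,\dd z\lesssim D^{-9/4}.
\]

\smallskip

\emph{Conclusion.} We may thus replace $\mathcal W$ by $\mathcal M$ in \eqref{eq_pressure}, at a cost $o(D^{-2})$. Theorem \ref{Theorem_density}, \eqref{eq_field} and \eqref{eq_Maxwell} then give
\[
P=\int\theta'(z)\Big(\frac{\rho_*(z)}\beta-\frac{U'(z)^2}{2\beta^2}\Big)\dd z+o(D^{-2}).
\]
By \eqref{eq_plates} we have $U'=-(2\pi/D)\cot(\pi z/D)$, so the expression in parentheses is identically $2\pi^2/(\beta^2D^2)$. Since $\int\theta'=1$, the theorem follows.
\end{proof}

\end{document}
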